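\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\gl}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title{The stochastic Bessel operator for products of random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dumitriu and Edelman represented the singular values of a Gaussian matrix by those of a bidiagonal matrix with independent $\chi$ entries, and the stochastic Bessel operator is the continuum limit of their model. We extend this theory to products of any number $M$ of matrices. We prove that the squared singular values of a product of real, complex or quaternionic Gaussian matrices have exactly the law of the $(M+1)$-th powers of the eigenvalues of a matrix with two non-zero diagonals, built from independent $\chi$ variables. The model realizes the product for every $\beta>0$. We deduce that the hard edge is the spectrum of a random differential operator of order $M+1$. When $M$ is proportional to the dimension, the largest singular values are described by a random operator with delay. For $\beta=2$ these are new representations of known determinantal processes; for other $\beta$, including real matrices, they identify the limits. At high temperature, the hard edge converges to the increments of a Brownian last passage percolation on a cylinder, which extends the limit found by Dumaz and Magaldi \cite{DM} for one matrix.
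\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection*{Products of Wishart matrices.}
Throughout the paper, $M\ge1$ is an integer, and
\[
r:=M+1,\qquad \ba=(a_1,\dots,a_M)\in(-1,\infty)^M,\qquad a_0:=0 .
\]
Suppose first that $\beta\in\{1,2,4\}$ and that the $a_i$ are integers. Let $G_1,\dots,G_M$ be independent matrices, $G_i$ of size $(n+a_i)\times(n+a_{i-1})$, with i.i.d.\ real, complex or quaternionic standard Gaussian entries, normalized by $\E|g|^2=1$. We study the $n$ eigenvalues of
\begin{equation}\label{product}
X^*X,\qquad X:=G_M\cdots G_1 .
\end{equation}

For $M=1$ they form the $(\beta,a)$-Laguerre ensemble. Dumitriu and Edelman \cite{DE} gave a bidiagonal model of this ensemble for all $\beta>0$. Following a prediction of Edelman and Sutton \cite{ES}, Ram\'irez and Rider \cite{RR} derived from it the stochastic Bessel operator (SBO), whose spectrum is the hard edge limit. Dumaz and Magaldi \cite{DM} recently described this spectrum as $\beta\to0$ in terms of reflected Brownian motions.

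For $M\ge2$, the exact local theory is a theory of complex matrices. When $\beta=2$ the eigenvalues of \eqref{product} are determinantal \cite{AIK}. Their hard edge limit is the Meijer $G$ process of Kuijlaars and Zhang \cite{KZ}. When $M$ is proportional to $n$, the largest ones converge to another determinantal process, found in \cite{ABK,LWW}, which interpolates between Airy and Gaussian statistics. These results rest on integration formulas that are specific to the unitary group. The method of \cite{DE} does not apply either: Householder reflections make the factors triangular, but not sparse.

For general $\beta$, products are defined through Jack polynomials. Let $J_\kappa$ be the Jack polynomial of parameter $2/\beta$, normalized so that $p_1^{|\kappa|}$ has coefficient $1$ in its expansion in power sums. Then \cite[VI.10]{Mac}
\[
J_\kappa(1^d)=[d]_\kappa:=\prod_{(i,j)\in\kappa}\Big(d-i+1+\frac2\beta(j-1)\Big).
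\]
In the sense of Gorin and Marcus \cite{GM}, multiplying independent $\beta$-ensembles means multiplying their moments $\E J_\kappa/J_\kappa(1^n)$. Ahn \cite{Ahn} studied such products of $\beta$-Jacobi ensembles. For $M$ proportional to $n$ he proved tightness at the upper edge and convergence of moments, the limiting process remaining conjectural for $\beta\ne2$. In the same regime, Hanin and Nica \cite{HN} found the limit law of the norm of the image of a fixed vector. To the best of our knowledge, no sparse model of \eqref{product} was known for general $M$, and neither local limit had been identified for real matrices.

\subsection*{A matrix model with two diagonals.}
Let $\beta>0$ and $\ba$ be arbitrary. Set $d_0:=0$ and
\begin{equation}\label{dims}
d_{jr-i}:=j+a_i\qquad(j\ge1,\ 0\le i\le M),
\end{equation}
so that $d_{k+r}=d_k+1$ for all $k\geq 0$. Let $\gamma_k:=\chi^2_{\beta d_k}/\beta$, $k\ge1$, be independent. Define the $nr\times nr$ matrix $H$ by
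\begin{equation}\label{model}
H_{k,k+1}:=1,\qquad H_{k,k-M}:=\gamma_{k-1}\gamma_{k-2}\cdots\gamma_{k-M},
\end{equation}
all other entries being zero. Our main result is the following.

\begin{theorem}[Matrix model for products]\label{theoModel}
Almost surely, $\det(z-H)=\prod_{i=1}^n(z^r-\gl^{(n)}_i)$ with $0<\gl^{(n)}_1<\dots<\gl^{(n)}_n$. Moreover:
\begin{itemize}
\item[(a)] If $\beta\in\{1,2,4\}$ and the $a_i$ are integers, $\gl^{(n)}$ has the law of the spectrum of \eqref{product}.
\item[(b)] For all $\beta$ and $\ba$, and every partition $\kappa$,
\[
\E J_\kappa(\gl^{(n)})=J_\kappa(1^n)\prod_{i=1}^M[n+a_i]_\kappa ,
\]
and $\gl^{(n)}$ is the limit in law of rescaled products of $M$ $\beta$-Jacobi ensembles, in the precise sense of \eqref{jacobilimit} below.
\end{itemize}
\end{theorem}

Thus $\gl^{(n)}$ is the product of the $(\beta,a_i)$-Laguerre ensembles. For $M=1$, \eqref{model} is a rewriting of the model of \cite{DE}. For $M=n=2$, the theorem says that the trace and the determinant of $X^*X$ are jointly distributed as
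\[
\gamma_1\gamma_2+\gamma_2\gamma_3+\gamma_3\gamma_4+\gamma_4\gamma_5\qquad\text{and}\qquad\gamma_1\gamma_2\gamma_4\gamma_5 .
\]

\subsection*{The stochastic Bessel operator of order $M+1$.}
Let $b_0,\dots,b_M$ be independent standard Brownian motions. For $x\ge0$ put
\[
W_i(x):=a_ix+\sqrt{2/\beta}\;b_i(x)\quad(0\le i\le M),\qquad W_{i+r}(x):=W_i(x)-x .
\]
The functions $\phi_\ell:=e^{W_\ell-W_{\ell-1}}$, $\ell\ge1$, are $r$-periodic in $\ell$. We define
\[
\mathfrak G_{\beta,\ba}:=(-1)^M\,\frac1{\phi_r}\frac d{dx}\cdots\frac1{\phi_2}\frac d{dx}\,\frac1{\phi_1}\frac d{dx}.
\]
With $V_i:=W_i-W_0$, this is formally $(-1)^Me^x(\partial_x-V_M')\cdots(\partial_x-V_1')\partial_x$. We impose a Dirichlet condition at $0$ and ask that the $M$ intermediate derivatives vanish at infinity. Rigorously, $\mathfrak G_{\beta,\ba}$ is defined by its inverse
\begin{equation}\label{inverse}
\mathfrak Kf(x):=\int_{0<x_1<\dots<x_r}1_{\{x_1\le x\}}\,\phi_1(x_1)\cdots\phi_r(x_r)\,f(x_r)\,dx_1\cdots dx_r ,
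\end{equation}
acting on bounded continuous functions on $\R_+$. For $M=1$ this is the inverse of the SBO used in \cite{RR}.

\begin{theorem}[Hard edge limit]\label{theoHard}
Almost surely, $\mathfrak K$ is bounded and its non-zero eigenvalues are positive. Their inverses form a sequence $0<\Lambda_1\le\Lambda_2\le\cdots$ such that
\begin{equation}\label{Zk}
\prod_{i\ge1}\Big(1+\frac z{\Lambda_i}\Big)=\sum_{k\ge0}Z_kz^k,\qquad Z_k:=\int_{0<x_1<\dots<x_{kr}}\prod_{\ell=1}^{kr}\phi_\ell(x_\ell)\,dx_\ell .
\end{equation}
As $n\to\infty$, $(n\gl^{(n)}_i)_{i\ge1}$ converges to $(\Lambda_i)_{i\ge1}$ in finite-dimensional distributions.
\end{theorem}

Here and in the next theorem, eigenvalues are repeated according to the multiplicity of the corresponding zero of the entire function. For $\beta=2$ and integer $a_i$, comparison with \cite{KZ} shows that the spectrum of $\mathfrak G_{2,\ba}$ is the Meijer $G$ process.

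\subsection*{A number of factors proportional to the dimension.}
Fix $\tau>0$ and a standard Brownian motion $b$. Set
\[
\varphi(x):=\exp\Big(\sqrt{2/\beta}\,\big(b(x+\tau)-b(x)\big)-\frac\tau\beta-x\Big),\qquad
\mathfrak Tf(x):=\int_0^x\varphi(s)f(s+\tau)\,ds .
\]
A number $\Theta\neq0$ is an eigenvalue of $\mathfrak T$ when the equation $\Theta f'(x)=\varphi(x)f(x+\tau)$ has a non-zero bounded solution with $f(0)=0$.

\begin{theorem}[Largest eigenvalues of long products]\label{theoLong}
Almost surely, the non-zero eigenvalues of $\mathfrak T$ form a sequence $\Theta_1\ge\Theta_2\ge\dots>0$ such that
\begin{equation}\label{Zktau}
\prod_{i\ge1}(1+z\Theta_i)=\sum_{k\ge0}Z^\tau_kz^k,\qquad Z^\tau_k:=\int_{x_1>0,\ x_{\ell+1}>x_\ell+\tau}\ \prod_{\ell=1}^k\varphi(x_\ell)\,dx_\ell .
\end{equation}
Let $\ba=0$ and $n,M\to\infty$ with $M/n\to\tau$. Then $(n^{-M-1}\gl^{(n)}_{n+1-i})_{i\ge1}$ converges to $(\Theta_i)_{i\ge1}$ in finite-dimensional distributions.
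\end{theorem}

This extends the process of \cite{ABK,LWW} to every $\beta>0$. The proof also gives a simple limit law for the Hilbert--Schmidt norm of the product: $n^{-M-1}\operatorname{tr}X^*X$ converges to $\int_0^\infty\varphi$.

\subsection*{The high-temperature limit.}
We now fix $M$ and let $\beta\to0$. Let $B_0,\dots,B_M$ be independent standard Brownian motions, $Y_i(t):=B_i(t)+a_it/2$ and $Y_{i+r}(t):=Y_i(t)-t/2$. Set $\cL_0:=0$ and
\[
\cL_k:=\sup_{0\le t_1\le\dots\le t_{kr}}\ \sum_{\ell=1}^{kr}(Y_\ell-Y_{\ell-1})(t_\ell),\qquad \mu_k:=\cL_k-\cL_{k-1}.
\]
The variable $\cL_k$ is a last passage time over paths that wind $k$ times around a cylinder made of $r$ Brownian lines.

\begin{theorem}[High temperature]\label{theoHot}
Almost surely $\mu_1\ge\mu_2\ge\dots>0$ and $\mu_k\to0$. In finite-dimensional distributions:
\begin{itemize}
\item[(a)] $(\beta\ln(1/\Lambda_k))_{k\ge1}$ converges to $(\mu_k)_{k\ge1}$ as $\beta\to0$;
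\item[(b)] $(\beta\ln(1/\gl^{(n)}_k))_{k\ge1}$ has the same limit when first $\beta\to0$ and then $n\to\infty$.
\end{itemize}
\end{theorem}

\subsection*{Comments and further results.}

\subsubsection*{Reflected Brownian motions}
Let $U_i:=Y_i-Y_0$ and $R_0:=0$, and let
\[
R_i(t):=\sup_{s\le t}\big(R_{i-1}(s)+U_i(s)-U_i(t)\big)
\]
be the path $-U_i$ reflected off $R_{i-1}$. By \eqref{block} below, $\mu_1=\sup_t(R_M(t)-t/2)$. Hence $\mu_1>\mu$ exactly when the top one of $M$ successively reflected Brownian motions crosses the line $\mu+t/2$. For $M=1$ and $a\ge0$, this is \cite[Theorem 3]{DM} after a change of time by a factor $2$. In that case, part (b) reduces to the matching of the two limits in \cite[Conjecture 1.4]{DM}.

\begin{remark}[Negative parameters]
For $M=1$ and $a\in(-1,0)$, part (b) disagrees with \cite[Remark 1.5]{DM}. The reason is the boundary condition at infinity, which matters when $a<0$. Counting explosions of the Riccati diffusion then corresponds to a Dirichlet condition, whereas the limit \eqref{inverse} of the Laguerre ensemble carries a Neumann condition. See the erratum to \cite{RR}.
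\end{remark}

\subsubsection*{Polymers}
Formula \eqref{paths} below expresses the coefficients of the characteristic polynomial of \eqref{product} through partition functions of a log-gamma polymer \cite{Sep} wrapped on a cylinder. In the same way, $Z_k$ is a partition function of an O'Connell--Yor polymer \cite{OY} on a cylinder.

\subsubsection*{Origin of the tools}
Matrices shaped like \eqref{model} are Lax matrices of the Bogoyavlensky lattices, and the interlacing of their spectra is classical, see e.g.\ \cite{AKV}. The change of variables in Section \ref{secModel} is a time discretization of these lattices studied by Suris \cite{Suris}. Spohn \cite{Spohn} related the Toda lattice to the models of \cite{DE}, and random Bogoyavlensky matrices appear in \cite{GGGM}. If each $\gamma_k$ is replaced by its mean, the recurrence \eqref{rec} becomes a contiguous relation for ${}_rF_0$, as in \cite{PSZ}. Identifying a law by descending from infinite dimension is in the spirit of \cite{AN}, and describing a limiting spectrum by iterated integrals is in the spirit of \cite{VV}.

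\subsubsection*{Scope}
Theorem \ref{theoModel} is an identity in law, and is not obtained by conjugating $X$. It says nothing about singular vectors, or about the joint law for different values of $M$. We do not treat non-Gaussian entries.

\section{Strategy of proof}

We write $\theta:=\beta/2$, so that $\gamma_k$ is a Gamma variable of shape $\theta d_k$ and rate $\theta$. The elementary symmetric functions are denoted by $e_k$.

\subsection{Characteristic polynomials and spectral weights.}
Let $c_k:=\gamma_{k-1}\cdots\gamma_{k-M}$ for $k\ge r$, and $c_k:=0$ for $k<r$. Define polynomials by $P_k:=1$ for $k<0$ and
\begin{equation}\label{rec}
P_k(u)=P_{k-1}(u)+u\,c_k\,P_{k-r}(u).
\end{equation}
An expansion along the last row shows that the upper left $k\times k$ corner of $H$ has characteristic polynomial $z^kP_k(-z^{-r})$.

\begin{lemma}[Interlacing]\label{lemInter}
Let $k\ge0$ and $m:=\lfloor k/r\rfloor$. Then $P_k(u)=\prod_{i=1}^m(1+ux^k_i)$ with $x_1^k>\dots>x_m^k>0$. With the convention $x_i^k:=0$ for $i>m$,
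\[
x_i^{k-1}<x_i^k\quad(1\le i\le m),\qquad x^k_{i+1}<x_i^{k-r}\quad(1\le i<m).
\]
\end{lemma}

\begin{proof}
We use induction on $k$, the case $k<r$ being trivial. Put $A(z):=\prod_{i\le m}(z-x_i^{k-1})$ and $B(z):=\prod_{i<m}(z-x_i^{k-r})$. Then $z^mP_k(-1/z)=A(z)-c_kB(z)$.

For $i<m$, the induction hypothesis gives $x_i^{k-1}>x_i^{k-r}>x_{i+1}^{k-1}$. Indeed, the last number is either $0$ or smaller than $x_i^{k-1-r}<x_i^{k-r}$. So $B/A$ has positive residues. It decreases from $+\infty$ to $0$ between $x_i^{k-1}$ and the next zero of $B$ to the right, or $+\infty$ if $i=1$. It takes the value $1/c_k$ once in each of these $m$ intervals, which proves the claim.
\end{proof}

The case $k=nr$ is the first assertion of Theorem \ref{theoModel}, with $\gl^{(n)}$ equal to $x^{nr}$ in reverse order. The lemma also gives $x_1^k>x_1^{k-1}>x_2^k>\dots>x_m^k>x_m^{k-1}\ge0$. By partial fractions,
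\begin{equation}\label{weights}
\frac{P_{k-1}(u)}{P_k(u)}=w_0+\sum_{i=1}^m\frac{w_i}{1+ux_i^k},\qquad\sum_{i=0}^mw_i=1,
\end{equation}
where $w_1,\dots,w_m>0$ and $w_0\ge0$. We have $w_0=0$ if and only if $r$ divides $k$, that is, if and only if $d_k=m$. Otherwise $d_k>m$. The key step of the paper is the following statement.

\begin{proposition}[Dirichlet weights]\label{propDir}
For $k\ge r$, the vector $(w_0,\dots,w_m)$ is independent of $x^k$. It has the Dirichlet law with parameters $(\theta(d_k-m),\theta,\dots,\theta)$, where a parameter $0$ means that $w_0=0$.
\end{proposition}

For $M=1$ one can compute the Jacobian of the map $\gamma\mapsto(x^k,w)$. For $M\ge2$ this map loses dimensions, so we argue by symmetry instead. We construct transformations of $\gamma$ that fix $x^k$ and multiply the weights, and show that only the Dirichlet law transforms in the right way.

The proposition means that passing from $x^k$ to $x^{k-1}$ acts on the spectrum like the removal of one row and one column from a rotation invariant matrix of size $d_k$. Theorem \ref{theoModel} follows by starting from a very large $k$, where a law of large numbers applies.

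\subsection{From coefficients to eigenvalues.}
The matrix $H$ is not symmetric, so we obtain the limit theorems from the coefficients of $P_{nr}$.

\begin{lemma}\label{lemVolterra}
Let $\zeta(z)=\sum_{k\geq 0}\zeta_kz^k$ with $\zeta_0=1$ and $0<\zeta_k\le C^k/(k!)^2$.
\begin{itemize}
\item[(i)] Let $x^{(n)}$ be finite non-increasing sequences of positive numbers with $e_k(x^{(n)})\to\zeta_k$ for each $k$. Then $\zeta(z)=\prod_{i\ge1}(1+zx_i)$ with $x_1\ge x_2\ge\dots>0$, and $x_i^{(n)}\to x_i$ for each $i$.
\item[(ii)] Let $\sigma$ be a finite measure on $\{(s,t):0<s\le t\}$ whose first marginal has no atom, and suppose that $\zeta_k=\sigma^{\otimes k}(t_1<s_2,\dots,t_{k-1}<s_k)$. On bounded continuous functions, the non-zero eigenvalues of $Kf(x):=\int1_{\{s\le x\}}f(t)\,d\sigma$ are the numbers $-1/z$ with $\zeta(z)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Since $e_k\le e_1^k/k!$, the polynomials $\prod_i(1+zx_i^{(n)})$ converge to $\zeta$ locally uniformly. By Hurwitz's theorem, the zeros of $\zeta$ are negative and are the limits of their zeros, with multiplicity. The function $\zeta$ has order at most $1/2$ and is not a polynomial. Hadamard's theorem gives the infinite product.

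(ii) Let $Af(x):=\int1_{\{s>x\}}f(t)\,d\sigma$, so that $Kf=Af(0)-Af$. We have $\|A^k\|=A^k1(0)=\zeta_k$, hence $1-zA$ is invertible for all $z$. The equation $f=-zKf$ holds if and only if $(1-zA)f$ is a constant $c$ and $f(0)=0$. The first condition means $f=c\sum_kz^kA^k1$, and then $f(0)=c\,\zeta(z)$.
\end{proof}

\begin{proposition}[Convergence of the coefficients]\label{propCoef}
Almost surely, $Z_k$ and $Z_k^\tau$ are positive and bounded by $C^k/(k!)^2$ for a random $C$. Jointly in $k$, in law:
\begin{itemize}
\item[(a)] for fixed $M$, $e_k\big(1/(n\gl^{(n)})\big)\to Z_k$;
\item[(b)] for $\ba=0$ and $M/n\to\tau$, $e_k\big(n^{-r}\gl^{(n)}\big)\to Z^\tau_k$.
\end{itemize}
\end{proposition}

Theorems \ref{theoHard} and \ref{theoLong} follow from this proposition, Skorokhod's representation theorem and Lemma \ref{lemVolterra}. For Theorem \ref{theoHard}, $\sigma$ is the image of $1_{\{x_1<\dots<x_r\}}\prod_\ell\phi_\ell(x_\ell)dx_\ell$ under $x\mapsto(x_1,x_r)$. For Theorem \ref{theoLong}, it is the image of $\varphi(s)ds$ under $s\mapsto(s,s+\tau)$.

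Section \ref{secModel} proves Proposition \ref{propDir} and Theorem \ref{theoModel}. Section \ref{secCoef} proves Proposition \ref{propCoef}, and Section \ref{secHot} proves Theorem \ref{theoHot}.

\section{The law of the matrix model}\label{secModel}

\subsection{An isospectral change of variables.}
Fix $K\ge r$ and $m:=\lfloor K/r\rfloor$. Write $x=x^K$, and let $w$ be the weights \eqref{weights} for $k=K$. Both depend only on $\gamma=(\gamma_1,\dots,\gamma_{K-1})$. In this subsection and the next we set $\gamma_k:=0$ for $k\notin[1,K-1]$, so that $P_k=P_K$ for $k\ge K$.

Fix $\delta>0$. For $y\in(0,\infty)^{K-1}$, also extended by zero, put
\[
v_k:=y_{k-1}\cdots y_{k-M},\qquad h_k:=1+\delta v_k .
\]
Note that $h_k=1$ unless $r\le k\le K$. Define
\begin{equation}\label{suris}
\gamma_k=y_k\,h_k,\qquad\tilde\gamma_k=y_k\,h_{k+r}.
\end{equation}
The factor $h_k$ involves only the $y_j$ with $j<k$, and $h_{k+r}$ only those with $j>k$. In logarithmic coordinates, $y\mapsto\gamma$ and $y\mapsto\tilde\gamma$ are therefore triangular bijections with Jacobian $1$. So $\gamma\mapsto\tilde\gamma$ is a bijection of $(0,\infty)^{K-1}$ that preserves the measure $\prod_kd\gamma_k/\gamma_k$. We put a tilde on all quantities computed from $\tilde\gamma$.

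\begin{lemma}\label{lemIso}
We have $\tilde x=x$, and
\begin{gather}
\tilde w_0=h_Kw_0,\qquad\tilde w_i=\frac{h_K\,w_i}{1+\delta x_i}\quad(1\le i\le m),\label{wtilde}\\
\sum_k\tilde\gamma_k=\sum_k\gamma_k,\qquad\prod_{k=1}^{K-1}\Big(\frac{\tilde\gamma_k}{\gamma_k}\Big)^{d_k}=\frac{h_K^{d_K}}{\prod_{i=1}^m(1+\delta x_i)} .\label{conserved}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{suris}, for every integer $k$,
\begin{equation}\label{cs}
c_k=v_k\,h_{k-1}\cdots h_{k-M},\qquad\tilde c_k=v_k\,h_{k+1}\cdots h_{k+M}.
\end{equation}
Let $Q_k:=\delta P_{k+r}-u\,h_{k+1}\cdots h_{k+r}P_k$. We claim that $Q_k=(\delta-u)\tilde P_k$. This is clear for $k<0$. For any $k$, write $\Pi:=h_{k+1}\cdots h_{k+M}$, so that $c_{k+r}=v_{k+r}\Pi$ and $\tilde c_k=v_k\Pi$. By \eqref{rec} at index $k+r$,
\[
Q_k-Q_{k-1}=u\Pi\,\big(\delta v_{k+r}P_k-h_{k+r}P_k+h_kP_{k-1}\big)=u\Pi\,(h_kP_{k-1}-P_k).
\]
By \eqref{cs} and \eqref{rec} at index $k$,
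\[
u\tilde c_kQ_{k-r}=u\Pi\,\big(\delta v_kP_k-h_k\,uc_kP_{k-r}\big)=u\Pi\,(h_kP_{k-1}-P_k).
\]
So $Q_k$ satisfies the recurrence of $\tilde P_k$, and the claim follows.

For $k=K$ the claim reads $\tilde P_K=P_K$, that is $\tilde x=x$. For $k=K-1$ it reads
\[
(\delta-u)\frac{\tilde P_{K-1}}{P_K}=\delta-u\,h_K\frac{P_{K-1}}{P_K}.
\]
Comparing the residues at $u=-1/x_i$ and the leading terms as $u\to\infty$ gives \eqref{wtilde}.

Both sums in \eqref{conserved} are equal to $\sum_ky_k+\delta\sum_ky_ky_{k+1}\cdots y_{k+M}$. The product in \eqref{conserved} is $\prod_{k=1}^{K-1}(h_{k+r}/h_k)^{d_k}$. Since $d_0=0$, the exponent of $h_j$ in it is $d_{j-r}-d_j=-1$ for $r\le j<K$, and $d_{K-r}=d_K-1$ for $j=K$. So the product equals $h_K^{d_K}/\prod_{j\le K}h_j$. Finally, by \eqref{cs}, the sequence $\prod_{j\le k}h_j$ satisfies \eqref{rec} with $u=\delta$. Hence $\prod_{j\le K}h_j=P_K(\delta)=\prod_i(1+\delta x_i)$.
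\end{proof}

\subsection{Proof of Proposition \ref{propDir}.}
Let $I:=\{1,\dots,m\}$ if $r$ divides $K$, and $I:=\{0,\dots,m\}$ otherwise. Put $x_0:=0$. The open simplex indexed by $I$ is a group under coordinatewise multiplication followed by normalization. The logarithm identifies it with the vector space $\R^I/\R(1,\dots,1)$. With respect to Haar measure, the Dirichlet law of the proposition has a density proportional to
\[
\rho(w):=w_0^{\theta(d_K-m)}\prod_{i=1}^mw_i^\theta ,
\]
the first factor being absent when $0\notin I$.

With respect to $\prod_kd\gamma_k/\gamma_k$, the vector $\gamma$ has a density proportional to $\pi(\gamma):=\prod_k\gamma_k^{\theta d_k}e^{-\theta\gamma_k}$. Lemma \ref{lemIso} gives
\[
\frac{\pi(\tilde\gamma)}{\pi(\gamma)}=\frac{h_K^{\theta d_K}}{\prod_i(1+\delta x_i)^\theta}=\frac{\rho(\tilde w)}{\rho(w)} .
\]
It also shows that $\tilde w=g_\delta(x)\cdot w$, where $g_\delta(x)$ is the group element with coordinates proportional to $1/(1+\delta x_i)$. Changing variables from $\gamma$ to $\tilde\gamma$, we obtain for all measurable $F\ge0$
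\[
\E\Big[\frac{F(x,g_\delta(x)\cdot w)}{\rho(w)}\Big]=\E\Big[\frac{F(x,w)}{\rho(w)}\Big].
\]

Let $\nu_x$ be the conditional law of $w$ given $x$. For almost every $x$, the Radon measure $\rho^{-1}\nu_x$ is thus invariant under $g_\delta(x)$ for all rational $\delta>0$. Its stabilizer is a closed subgroup of a vector space. It contains the connected curve $\{g_\delta(x):\delta\ge0\}$, which passes through the identity, so it contains the linear span of this curve.

This span is the whole space. Indeed, suppose that $\sum_{i\in I}\alpha_i=0$ and that $\sum_{i\in I}\alpha_i\ln(1+\delta x_i)=0$ for all $\delta$. Since $x_1,\dots,x_m$ are distinct and positive, $\alpha_1=\dots=\alpha_m=0$, and then $\alpha=0$. Therefore $\rho^{-1}\nu_x$ is a Haar measure, and $\nu_x$ is the Dirichlet law for almost every $x$. \qed

\subsection{Proof of Theorem \ref{theoModel}.}
Let $x\in(0,\infty)^m$ be non-increasing and let $d\ge m$ be real. Draw $w$ from the Dirichlet law with parameters $(\theta(d-m),\theta,\dots,\theta)$, and set $q:=(\sqrt{w_1},\dots,\sqrt{w_m})^\intercal$. We denote by $\sD_d(x)$ the non-increasing list of non-zero eigenvalues of
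\begin{equation}\label{rankone}
(I-qq^\intercal)^{1/2}\diag(x)\,(I-qq^\intercal)^{1/2}.
\end{equation}
It has $m$ entries if $d>m$, and $m-1$ entries if $d=m$. Each application of such a map uses new independent weights. For fixed $w$, the min-max principle shows that
\begin{equation}\label{mono}
c\,x\le y\le C\,x\quad\Longrightarrow\quad c\,\sD_d(x)\le\sD_d(y)\le C\,\sD_d(x)
\end{equation}
coordinatewise. By the rank one determinant formula, $x'=\sD_d(x)$ satisfies
\begin{equation}\label{secular}
\prod_i(1+ux_i')=\prod_i(1+ux_i)\,\Big(w_0+\sum_{i=1}^m\frac{w_i}{1+ux_i}\Big).
\end{equation}
Proposition \ref{propDir} therefore implies that
\begin{equation}\label{descent}
x^{k-1}\ \text{has the law of}\ \sD_{d_k}(x^k).
\end{equation}

We use two classical facts about these maps.

\emph{Corners.} Let $\beta\in\{1,2,4\}$ and let $d$ be an integer. Take a self-adjoint $d\times d$ matrix that is invariant under conjugation and has non-zero spectrum $x$. Then its $(d-1)\times(d-1)$ corner has non-zero spectrum distributed as $\sD_d(x)$, see \cite[Section 4.2]{For}.

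\emph{Jack polynomials.} For all $\beta>0$ and $d\ge m$,
\begin{equation}\label{jack}
[d]_\kappa\;\E J_\kappa(\sD_d(x))=[d-1]_\kappa\,J_\kappa(x).
\end{equation}
For $d=m$, the vector $\sD_d(x)$ has the Dixon--Anderson density \cite[Section 4.2]{For}, and \eqref{jack} is the integral formula of \cite[Section 6]{OO}. For an integer $d>m$, apply that case to $d$ points and let $d-m$ of them tend to $0$. By \eqref{secular}, $J_\kappa(\sD_d(x))$ is a polynomial in $w$, so both sides of \eqref{jack} are rational in $d$. The identity thus extends to real $d$.

\medskip
\emph{Step 1: moments.} Let $L>n$, and let $\kappa$ have at most $n$ parts; otherwise both sides of the formula in (b) vanish. By \eqref{dims}, \eqref{descent} and \eqref{jack},
\begin{equation}\label{telescope}
\E J_\kappa(x^{nr})=\prod_{i=0}^M\frac{[n+a_i]_\kappa}{[L+a_i]_\kappa}\ \E J_\kappa(x^{Lr}).
\end{equation}
Unrolling \eqref{rec} gives
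\begin{equation}\label{rods}
e_j(x^K)=\sum c_{k_1}\cdots c_{k_j},
\end{equation}
where the sum runs over $r\le k_1<\dots<k_j\le K$ with gaps at least $r$. Hence the first two power sums of $x^{Lr}$ are $p_1=\sum_kc_k$ and $p_2=\sum_{|k-l|<r}c_kc_l$, with indices at most $Lr$.

As $k\to\infty$, $c_k/(k/r)^M\to1$ in all moments. So $L^{-r}p_1\to1$ and $L^{-2r}p_2\to0$ in all moments. Since $p_j\le p_2^{j/2}$ for $j\ge2$, we get for every $\kappa$
\begin{equation}\label{lln}
\E J_\kappa(x^{Lr})\sim L^{r|\kappa|}.
\end{equation}
Letting $L\to\infty$ in \eqref{telescope} proves the moment formula. These moments grow too fast to determine the law in general, so a second step is needed.

\medskip
\emph{Step 2: the law.} Let $\sT_L$ be the random map on $n$ points that applies, successively for $i=1,\dots,M$, the maps $\sD_{L+a_i},\sD_{L-1+a_i},\dots,\sD_{n+1+a_i}$. The vector $\sT_L(1^n)$ lies in $[0,1]^n$ and has normalized Jack moments $\prod_{i=1}^M[n+a_i]_\kappa/[L+a_i]_\kappa$. It is the product of $M$ $\beta$-Jacobi ensembles in the sense of \cite{GM,Ahn}. We claim that
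\begin{equation}\label{jacobilimit}
L^M\,\sT_L(1^n)\longrightarrow x^{nr}\quad\text{in law, as }L\to\infty .
\end{equation}

By \eqref{descent}, $x^{nr}$ is obtained in law from $x^{Lr}$ by applying the maps $\sD_{d_k}$ for $k=Lr,\dots,nr+1$. We may instead apply first $\sD_L,\dots,\sD_{n+1}$ and then $\sT_L$. Indeed, for a fixed input, both orders produce $n$ bounded points, with the same Jack moments by \eqref{jack}, hence with the same law.

Let $y^L$ be $L^{-M}$ times the image of $x^{Lr}$ under $\sD_L,\dots,\sD_{n+1}$. Then $x^{nr}$ has the law of $L^M\sT_L(y^L)$. By \eqref{jack} and \eqref{lln}, $\E J_\kappa(y^L)\to[n]_\kappa=J_\kappa(1^n)$ for all $\kappa$. In particular $\E\sum_i(y_i^L-1)^2\to0$. By \eqref{mono}, the coordinatewise ratio of $\sT_L(y^L)$ to $\sT_L(1^n)$ lies between $\min_iy_i^L$ and $\max_iy_i^L$. This proves \eqref{jacobilimit}, and completes (b).

\medskip
\emph{Step 3: Gaussian matrices.} Assume the hypotheses of (a). By the fact on corners, the $i$-th group of maps in $\sT_L$ sends $x$ to the non-zero spectrum of $O_i\diag(x)O_i^*$. Here $O_i$ is the $(n+a_i)\times n$ corner of a Haar orthogonal, unitary or symplectic matrix of size $L+a_i$. As $L\to\infty$, $\sqrt L\,O_i$ converges in law to a standard Gaussian matrix $\tilde G_i$. By \eqref{jacobilimit}, $x^{nr}$ is therefore obtained in law from $1^n$ by the $M$ independent steps
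\[
x\longmapsto\text{non-zero spectrum of }\tilde G_i\diag(x)\tilde G_i^* .
\]
The squared singular values of $X_i:=G_i\cdots G_1$ evolve in the same way. Indeed, $X_{i-1}X_{i-1}^*=S\diag(x)S^*$ for a matrix $S$ with $n$ orthonormal columns, and $G_iS$ is a standard Gaussian matrix independent of $X_{i-1}$. This proves (a). \qed

\medskip
We record a consequence for Section \ref{secHot}. Let $\ba^{+i}$ be $\ba$ with $a_i$ replaced by $a_i+1$.

\begin{lemma}[Lowering a parameter]\label{lemLower}
The map $\sD_{n+1+a_i}$ sends the law of $x^{nr}$ with parameter $\ba^{+i}$ to its law with parameter $\ba$.
\end{lemma}

\begin{proof}
As in Step 2, the maps $\sD_d$ with $d>n$ commute in law on $n$ points. So $\sD_{n+1+a_i}\circ\sT_L^{\ba^{+i}}(1^n)$ and $\sT_L^{\ba}\circ\sD_{L+1+a_i}(1^n)$ have the same law. Since $\sD_{L+1+a_i}(1^n)\to1^n$ in probability, the result follows from \eqref{mono} and \eqref{jacobilimit}.
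\end{proof}

\section{Convergence of the coefficients}\label{secCoef}

This section proves Proposition \ref{propCoef}. We use the following expansions of the polygamma functions. If $\gamma=\chi^2_{\beta d}/\beta$, then as $d\to\infty$,
\begin{equation}\label{loggamma}
\E\ln\gamma=\ln d-\frac1{\beta d}+O(d^{-2}),\qquad\operatorname{Var}\ln\gamma=\frac2{\beta d}+O(d^{-2}),
\end{equation}
and the fourth central moment of $\ln\gamma$ is $O(d^{-2})$.

\subsection{Paths on a cylinder.}
Write $\gamma_{j,i}:=\gamma_{jr-i}$. A \emph{block} is a sequence $\mathbf j=(j_1\ge\dots\ge j_r)$ of positive integers. Its range is $[j_r,j_1]$ and its weight is
\[
\omega(\mathbf j):=\prod_{i=1}^M\Big(\frac1{\gamma_{j_i,i}}\prod_{l=j_{i+1}}^{j_i-1}\frac{\gamma_{l,0}}{\gamma_{l,i}}\Big).
\]
We claim that
\begin{equation}\label{paths}
e_k(1/\gl^{(n)})=\sum\omega(\mathbf j^1)\cdots\omega(\mathbf j^k),
\end{equation}
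where the sum runs over all sets of $k$ blocks with disjoint ranges contained in $[1,n]$.

By \eqref{rec}, $P_{nr}$ is a sum over paths from $nr$ down to $0$ with short steps $-1$ and long steps $-r$. A path contributes a factor $u$ for each long step, and a factor $\gamma_k$ for each site $k$ that it does not visit. Label the site $jr-i$ by its column $j$ and its level $i$. A long step goes from $(j,i)$ to $(j-1,i)$. A short step goes from $(j,i)$ to $(j,i+1)$ if $i<M$, and from $(j,M)$ to $(j-1,0)$.

The coefficient $e_n(\gl^{(n)})$ comes from the path that stays at level $0$. The coefficient $e_{n-k}(\gl^{(n)})$ comes from the paths with $k$ excursions away from level $0$. The $r$ short steps of an excursion start in columns $j_1\ge\dots\ge j_r$, which form a block. The excursion visits $(l,i)$ for $j_{i+1}\le l\le j_i$ and $1\le i\le M$, and it misses $(l,0)$ for $j_r\le l<j_1$. So it multiplies the weight by $\omega(\mathbf j)$. Since $e_k(1/\gl)=e_{n-k}(\gl)/e_n(\gl)$, this proves \eqref{paths}.

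\subsection{The hard edge.}
For $x_1\le\dots\le x_r$ we have
\begin{equation}\label{contblock}
\phi_1(x_1)\cdots\phi_r(x_r)=e^{-x_r}\prod_{i=1}^Me^{V_i(x_i)-V_i(x_{i+1})}.
\end{equation}
Let $2\eta:=\min_{0\le i\le M}(1+a_i)>0$. If $V_i(x)$ is replaced by its mean $a_ix$, the exponent in \eqref{contblock} becomes
\[
-x_1-\sum_{i=1}^M(1+a_i)(x_{i+1}-x_i)\le-2\eta x_r .
\]
Since $V_i(x)-a_ix=o(x)$, there is an almost surely finite $C$ such that
\begin{equation}\label{dom}
\phi_1(x_1)\cdots\phi_r(x_r)\le Ce^{-\eta x_r}\le Ce^{-\eta(x_1+\dots+x_r)/r}.
\end{equation}
Hence $0<Z_k\le C^k(r/\eta)^{kr}/(kr)!$, which implies the stated bound because $r\geq2$.

For the discrete model, set
\[
t_j:=\sum_{l=j+1}^n\frac1l,\qquad V_i^n(j):=\sum_{l=j}^{n-1}\ln\frac{\gamma_{l,i}}{\gamma_{l,0}} .
\]
Then
\begin{equation}\label{discblock}
\frac{\omega(\mathbf j)}n=\frac1{j_1\cdots j_r}\times\Big[\frac{j_r}n\prod_{i=1}^M\frac{j_i}{\gamma_{j_i,i}}\,e^{V_i^n(j_i)-V_i^n(j_{i+1})}\Big].
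\end{equation}
The interval $[t_j,t_{j-1})$ has length $1/j$. By \eqref{paths}, $e_k(1/(n\gl^{(n)}))$ is thus the integral over $\R_+^{kr}$ of a step function, whose non-zero values are products of $k$ brackets as in \eqref{discblock}. We control this function with three facts.
\begin{itemize}
\item We have $j/n\le e^{-t_j}$, and $j/n=e^{-t_j}(1+O(1/j))$. Almost surely $j/\gamma_{j,i}\to1$ as $j\to\infty$, so these ratios are bounded.
\item By \eqref{loggamma} and the invariance principle, the walks $t_j\mapsto V_i^n(j)$, $1\le i\le M$, converge jointly in law to $(V_i)_{i}$, locally uniformly.
\item We have $\E V_i^n(j)=a_it_j+O(1)$ and $\operatorname{Var}V_i^n(j)=O(1+t_j)$. Kolmogorov's inequality on dyadic intervals of time shows that, for each $\eps>0$, the variables $\sup_j(|V_i^n(j)-a_it_j|-\eps t_j)$ are tight.
\end{itemize}
By the first and third facts, the argument for \eqref{dom} bounds the bracket by $C_n\exp(-\eta t_{j_r})$, where $(C_n)$ is tight. From any subsequence we can extract one along which, by Skorokhod's theorem, the convergences above and that of $C_n$ hold almost surely. The step function then converges almost everywhere to the integrand of $Z_k$, and it is dominated by a constant times $\exp(-\eta\sum_\ell x_\ell/r)$. Dominated convergence proves (a), for all $k$ at once.

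\subsection{Long products.}
Almost surely $\varphi(x)\le Ce^{-x/2}$. On the domain of integration in \eqref{Zktau} we have $x_\ell\ge(\ell-1)\tau$. So $0<Z_k^\tau\le(2C)^ke^{-\tau k(k-1)/4}$, which implies the stated bound.

For $\ba=0$ we have $d_{nr-l}=n-\lfloor l/r\rfloor$. For $0\le l\le(n-1)r$, put
\[
\varphi_n(l):=\frac{c_{nr-l}}{n^M}=\prod_{s=l+1}^{l+M}\frac{\gamma_{nr-s}}n .
\]
By \eqref{rods},
\begin{equation}\label{riemann}
e_k(n^{-r}\gl^{(n)})=n^{-k}\sum_{l_1\ge0,\ l_{i+1}\ge l_i+r}\varphi_n(l_1)\cdots\varphi_n(l_k).
\end{equation}
Note that $\sum_{s=l+1}^{l+M}\lfloor s/r\rfloor=l-\lfloor l/r\rfloor$. Fix $A>0$. For $l\le An$, \eqref{loggamma} gives
\[
\E\ln\varphi_n(l)=-\frac ln-\frac\tau\beta+o(1)
\]
uniformly. By the invariance principle, the centered partial sums of the $\ln\gamma_{nr-s}$, on the time scale $s/n$, converge to $\sqrt{2/\beta}\,b$. Hence $\varphi_n(\lfloor nx\rfloor)$ converges in law to $\varphi(x)$, uniformly on $[0,A]$. Since $r/n\to\tau$, the part of \eqref{riemann} with $l_k\le An$ converges to the part of $Z_k^\tau$ with $x_k\le A$, jointly in $k$.

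For the remaining part, the $k$ factors in \eqref{riemann} are independent, and
\[
\E\varphi_n(l)=\prod_{s=l+1}^{l+M}\Big(1-\frac{\lfloor s/r\rfloor}n\Big)\le e^{-l/(2n)} .
\]
Its expectation is therefore at most $C_ke^{-A/2}$, uniformly in $n$. Letting $A\to\infty$ proves (b). \qed

\section{The spectrum at high temperature}\label{secHot}

\begin{lemma}\label{lemTrop}
Let $x^\beta$ be non-increasing summable sequences of non-negative numbers. Suppose that $\beta\ln e_k(x^\beta)\to\ell_k\in\R$ as $\beta\to0$, for each $k\geq 0$, and put $m_k:=\ell_k-\ell_{k-1}$. Then $\beta\ln\sum_{j\ge k}x_j^\beta\to m_k$. If moreover $\ell_k\to\infty$ and $\ell_k=o(k)$, then $m_1\ge m_2\ge\dots>0$, $m_k\to0$, and $\beta\ln x_k^\beta\to m_k$.
\end{lemma}

\begin{proof}
The largest element of a set of $k$ indices is at least $k$. Also, the sum of the $x_j$ outside a set of $k-1$ indices is at least $\sum_{j\ge k}x_j$. Hence
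\[
\frac1k\sum_{j\ge k}x_j\le\frac{e_k(x)}{e_{k-1}(x)}\le\sum_{j\ge k}x_j .
\]
This gives the first claim, and shows that $(m_k)$ is non-increasing. Then $\ell_k=o(k)$ forces $m_k\to0$, and $\ell_k\to\infty$ forces $m_k>0$. Finally, choose $p$ with $m_p<m_k$ and use $x_k\le\sum_{j\ge k}x_j\le p\,x_k+\sum_{j\ge p}x_j$.
\end{proof}

\subsection{Proof of Theorem \ref{theoHot}(a).}
We couple all temperatures by setting $W_i(x):=Y_i(2\beta x)/\beta$. In the sum that defines $\cL_k$, each group of $r$ consecutive times $t_1\le\dots\le t_r$ contributes
\begin{equation}\label{block}
\Phi(t_1,\dots,t_r):=\sum_{i=1}^M\big(U_i(t_i)-U_i(t_{i+1})\big)-\frac{t_r}2 .
\end{equation}
As in \eqref{dom}, $\Phi\le C-\eta t_r/2$ almost surely. The variable $Z_k$ is $(2\beta)^{-kr}$ times the integral of $\exp(\beta^{-1}\sum\Phi)$ over ordered times. Laplace's method gives $\beta\ln Z_k\to\cL_k$ almost surely. Since $Z_k=e_k(1/\Lambda)$, it remains to check the last two hypotheses of Lemma \ref{lemTrop}.

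Fix $\eps>0$. A group with $\Phi>\eps$ lies in $[0,2C/\eta]$. By uniform continuity, its length $t_r-t_1$ is bounded below. So the number of such groups is bounded independently of $k$, and $\cL_k\le\eps k+O(1)$.

For a lower bound, use the groups with $t_2=\dots=t_r=\eps/p$ and $t_1\in\{\eps/(p+1),\eps/p\}$, for $p=k,\dots,1$. They give
\[
\cL_k\ge\sum_{p=1}^k\Big[\Big(U_1\big(\tfrac\eps{p+1}\big)-U_1\big(\tfrac\eps p\big)\Big)_+-\frac\eps{2p}\Big].
\]
The terms are independent and have summable variances. Their means are at least $(c\sqrt\eps-c'\eps)/p$ for constants $c,c'>0$. Taking $\eps$ small shows that $\cL_k\to\infty$. \qed

\subsection{Proof of Theorem \ref{theoHot}(b).}
We show that the two iterated limits obey the same recursion in $\ba$, and that both vanish as $\ba\to\infty$. We indicate the parameter by a superscript, and write $\ba+L$ for $(a_1+L,\dots,a_M+L)$.

\medskip
\emph{Step 1: the second limit.} As $\beta\to0$, the variables $\beta\ln(1/\gamma_{l,i})$ converge in law to $E_{l,i}:=2\mathcal E_{l,i}/(l+a_i)$, where the $\mathcal E_{l,i}$ are independent standard exponential variables. Give to a block the value
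\[
\hat\Phi(\mathbf j):=\sum_{i=1}^M\Big(E_{j_i,i}+\sum_{l=j_{i+1}}^{j_i-1}(E_{l,i}-E_{l,0})\Big).
\]
By \eqref{paths}, $\beta\ln e_k(1/\gl^{(n)})$ converges to the maximal total value of $k$ blocks with disjoint ranges in $[1,n]$. As $n\to\infty$, this maximum increases to a limit $\hat\cL_k$. At fixed $n$, $e_k$ is within a constant factor of the product of the $k$ largest entries. So the iterated limit in (b) is $\hat\mu_k:=\hat\cL_k-\hat\cL_{k-1}$, a non-increasing sequence, provided that the $\hat\cL_k$ are finite.

Almost surely $E_{l,i}\to0$ as $l\to\infty$. The series $\sum_l(E_{l,i}-E_{l,0})$ converges, because its terms have means and variances $O(l^{-2})$. So $\hat\Phi$ is bounded, and tends to $0$ uniformly as $j_r\to\infty$. Hence $\hat\cL_k$ is finite and $\hat\cL_k=o(k)$. The constant blocks give $\hat\cL_k\ge\sum_{l\le k}E_{l,1}\to\infty$.

We also have, almost surely,
\begin{equation}\label{vanish}
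\mu_1^{\ba+L}\to0\qquad\text{and}\qquad\hat\mu_1^{\ba+L}\to0\qquad\text{as }L\to\infty .
\end{equation}
Indeed, $\mu_1^{\ba+L}$ is the supremum of $\Phi-L(t_r-t_1)/2$. It decreases to the supremum of $\Phi$ on $\{t_1=t_r\}$, which is $0$. In $\hat\Phi$, the columns $l\le l_0$ contribute at most $\sum_{i\geq1}\sum_{l\le l_0}E_{l,i}$, which tends to $0$ as $L\to\infty$. The contribution of the other columns is non-increasing in $L$, and at $L=0$ it is uniformly small when $l_0$ is large.

\medskip
\emph{Step 2: the recursion.} Fix $i$. Let $x$ and $x'$ be the non-increasing sequences $1/(n\gl^{(n)})$ for the parameters $\ba^{+i}$ and $\ba$. In \eqref{rankone} we have $(I-qq^\intercal)^{-1}=I+qq^\intercal/w_0$. Lemma \ref{lemLower} and an expansion in principal minors give, in law and jointly in $k$,
\begin{equation}\label{minors}
e_k(x')=\sum_{|S|=k}\Big(1+\sum_{j\in S}\frac{\xi_j}{\xi_0}\Big)\prod_{j\in S}x_j .
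\end{equation}
Here the $\xi_j$ are standard Gamma variables, independent of each other and of $x$. Their shapes are $\theta(1+a_i)$ for $j=0$, and $\theta$ for $j\ge1$. As $\beta\to0$, the $\beta\ln(1/\xi_j)$ converge to independent exponential variables $F_j$, of rates $(1+a_i)/2$ and $1/2$.

By a diagonal argument, we can let $\beta\to0$ and $n\to\infty$ together so that $(\beta\ln e_k)_k$ converges in law to $(\cL_k)_k$ for both parameters. It suffices that $n$ grows fast enough. If $n$ grows slowly enough, the limit is $(\hat\cL_k)_k$ instead. We treat the first case, and the second is identical.

Write $\mu=\mu^{\ba^{+i}}$. By Lemma \ref{lemTrop}, $\beta$ times the logarithm of the part of \eqref{minors} with $S\subset[1,p]$ converges to
\[
\Psi_{k,p}(\mu):=\max_{S\subset[1,p],\,|S|=k}\Big(\sum_{j\in S}\mu_j+\big(F_0-\min_{j\in S}F_j\big)_+\Big).
\]
Let $\Psi_k:=\sup_p\Psi_{k,p}$ and $\Psi_0:=0$. Given $x$ and $\xi_0$, the rest of the sum has mean at most $(1+k\theta/\xi_0)\,e_{k-1}(x)\sum_{j>p}x_j$. By Markov's inequality, on the logarithmic scale this rest is asymptotically at most
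\[
F_0+\mu_1+\dots+\mu_{k-1}+\mu_{p+1}\le\Psi_k(\mu)+\mu_{p+1}.
\]
The last inequality uses the sets $S=\{1,\dots,k-1,j\}$ and the fact that $\inf_{j\ge k}F_j=0$. Letting $p\to\infty$, we find that $(\cL_k^{\ba})_k$ has the law of $(\Psi_k(\mu))_k$.

In other words, the random map $\mathsf S:\mu\mapsto(\Psi_k(\mu)-\Psi_{k-1}(\mu))_{k\ge1}$ sends the law of $\mu^{\ba^{+i}}$ to that of $\mu^{\ba}$. It also sends the law of $\hat\mu^{\ba^{+i}}$ to that of $\hat\mu^{\ba}$.

\medskip
\emph{Step 3: contraction.} For fixed $(F_j)$, the map $\mathsf S$ is $1$-Lipschitz for the supremum norm. To see this, let $N:=I+ff^\intercal$, where $f\in\R^p$ has entries $e^{(F_0-F_j)/(2\beta)}$. By the expansion in principal minors, $\Psi_{k,p}-\Psi_{k-1,p}$ is the limit as $\beta\to0$ of $\beta$ times the logarithm of the $k$-th largest eigenvalue of
\[
N^{1/2}\diag\big(e^{\mu_1/\beta},\dots,e^{\mu_p/\beta}\big)N^{1/2}.
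\]
By the min-max principle, this quantity is $1$-Lipschitz in $\mu$. The claim follows by letting $p\to\infty$.

Now pass from $\ba+L$ to $\ba$ in $ML$ steps, using the same random maps for both sequences. This couples $\mu^{\ba}$ and $\hat\mu^{\ba}$ so that
\[
\sup_k|\mu_k^{\ba}-\hat\mu_k^{\ba}|\le\max\big(\mu_1^{\ba+L},\hat\mu_1^{\ba+L}\big).
\]
By \eqref{vanish}, the two sequences have the same law. \qed

\end{document}
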